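\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}\newcommand{\A}{\mathcal A}\newcommand{\bH}{\mathbf H}
\newcommand{\MB}{\M_{\rm B}}\newcommand{\MD}{\M_{\rm Dol}}
\newcommand{\GL}{{\rm GL}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{Topology of real Hitchin systems and\\ Hodge theory of character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
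\maketitle

\begin{abstract}
A real structure on a curve determines a submanifold of the moduli space of rank $n$ Higgs bundles which is both a real integrable system and a complex affine character variety. For every $n$, and for generic local monodromies of finite order, we prove that its weight filtration is the perverse Leray filtration of the real Hitchin map, taken with respect to Kashiwara's self-dual $t$-structure. We also prove that the perverse Leray spectral sequence degenerates. The proof compares two estimates for harmonic forms near a distant Hitchin fibre.
\end{abstract}

\tableofcontents

\section{Introduction}
\stepcounter{subsection}

Since the work of Hitchin \cite{Hi} and Simpson \cite{Si1,Si2}, the character variety $\MB$ of a curve and its moduli space of Higgs bundles $\MD$ have been understood as two algebraic structures on one manifold $\M$. The first is affine, and its cohomology has a weight filtration $W$. The second carries the proper Hitchin map $h$, which gives a perverse Leray filtration $P$. De Cataldo, Hausel and Migliorini \cite{dCHM} showed that these filtrations agree in rank two, and predicted that the agreement pervades the non-Abelian Hodge theory of curves. It is now known for $\GL_n$ \cite{MS,HMMS,MSY}, and recent preprints treat ${\rm SL}_n$ \cite{OA} and all reductive groups \cite{Su}.

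These results concern holomorphic maps on holomorphic symplectic varieties. Suppose now that the curve has an antiholomorphic involution $\sigma$. Sending a local system $E$ to $\sigma^*E^\vee$ is an algebraic involution of $\MB$, and it is antiholomorphic on $\MD$. Its fixed locus $\M^\sigma$ is therefore a complex affine variety, a twisted character variety of the quotient Klein surface. At the same time it is the set of real points of $\MD$, and $h$ makes it a real integrable system \cite{BS}.

The mixed Hodge structure of $\M^\sigma$ has been studied through point counts \cite{BW,LRV}. The formula for its mixed Poincar\'e polynomial suggested by these counts turned out to be false \cite{Sc}. On the other side, the real Hitchin map is only semialgebraic, and neither the decomposition theorem nor the relative hard Lefschetz theorem applies to it. The variety $\M^\sigma$ may have odd dimension and cohomology of odd weight (Example \ref{ex}).

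We show that $P=W$ holds nevertheless. On a real base there are two middle perversities, and their truncations interlace. This gives a perverse filtration with twice the usual number of steps, which we index so that it can be compared directly with $W$; see \S\ref{perv}.

\begin{theorem}[``$P=W$'']\label{main}
Let $Z=\M^\sigma$, for any rank and any generic local monodromies of finite order. More generally, let $Z\subseteq\M$ be admissible in the sense of Definition \ref{adm}. Then, for all $j$ and $w$,
\[
P_wH^j(Z)=W_wH^j(Z),\qquad P_wH^j_c(Z)=W_wH^j_c(Z).
\]
\end{theorem}

The cohomological consequence of the decomposition theorem also survives. Let $\A$ be the Hitchin base, and let $\mathcal P^w$ be the cone of $\tau_{\le w-1}Rh_*\Q_Z\to\tau_{\le w}Rh_*\Q_Z$.

\begin{theorem}\label{deg}
For $Z$ as above, the maps $H^j(\A,\tau_{\le w}Rh_*\Q_Z)\to H^j(Z)$ are injective. Hence
\[
{\rm Gr}^W_wH^j(Z)\simeq H^j(\A,\mathcal P^w).
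\]
\end{theorem}

The whole of $\M$ is admissible, and for it we recover the known theorem. To our knowledge the real case is new. The closest earlier comparisons for non-holomorphic fibrations are due to Harder \cite{Ha}, who relates torus fibres to the weight filtration, and to Z.~Zhang \cite{Zh}, who uses perverse sheaves on a real base.

\medskip
Here is an outline of the argument. Put $d=\dim_\C Z$. Scaling the Higgs field by a large real number $t$ moves a fibre of $h$ towards the boundary of $\MB$. By a theorem of Huang and Su \cite{HS}, the Hitchin map is there approximately a function of the logarithmic distances to the boundary divisors. This allows us to put mixed Hodge structures on the cohomology of the fibres. The key result, Theorem \ref{key}, is that
\begin{equation}\label{bound}
\text{over a stratum of dimension $s$, the weights of $H^j(\text{fibre})$ are $\ge 2j-d+s$.}
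\end{equation}
This is precisely a perversity condition, and both theorems follow from it by duality.

We prove (\ref{bound}) by two estimates. A class of degree $j$ and weight $\le w$ has, near the scaled fibre, a harmonic representative of squared $L^2$-norm $O(t^{d-2j+w})$. Conversely, a harmonic form with a nonzero integral period on the fibre has the same period on about $t^s$ well separated fibres, so that its squared norm is at least $t^s$, up to powers of $\log t$. The principle that weights govern the growth of norms goes back to Schmid \cite{Sch}.

The only recent result that we use is the theorem of \cite{HS} just mentioned, stated below as Theorem \ref{hs}. We do not use the complex $P=W$ theorem. Our lower bound needs generic monodromy, so singular moduli spaces are not covered. We also leave open whether $Rh_*\Q_Z$ is the direct sum of the $\mathcal P^w$.

\medskip
Cohomology has rational coefficients. The parameter $t$ is always sufficiently large, and $\Lambda=\log t$. The constants implicit in $\lesssim$ and $O(\cdot)$ are independent of $t$ and of the point of $\M$. We set $dd^c=2i\partial\bar\partial$ and abbreviate plurisubharmonic to psh.

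\subsection{The moduli spaces}

\subsubsection{Character variety}
Let $\mathcal C=X/\Gamma$ be an orbifold curve, where $X$ is a compact Riemann surface of genus at least two and $\Gamma$ is a finite group of automorphisms. At each cone point $p$ fix a conjugacy class $c_p\subset\GL_n(\C)$ whose order divides that of $p$. We assume these data \emph{generic}: if one chooses $m\ge1$ of the $n$ eigenvalues of each $c_p$, then the product of all the chosen eigenvalues is $1$ exactly when $m=n$.

Let $\MB$ be the moduli space of local systems on $\mathcal C$ with these local monodromies. They are all irreducible, and $\MB$ is nonsingular and affine \cite[\S2.1]{HLRV}. Scalar classes $c_p$ give the twisted character varieties of \cite{dCHM} and their analogues in every coprime rank and degree.

\subsubsection{Higgs bundles and the Hitchin metric}
We regard a point of $\MB$ as a $\Gamma$-equivariant flat bundle $(E,\nabla)$ on $X$. A Hermitian metric splits $\nabla=\nabla^u+\Phi$ into a unitary connection and a Hermitian $1$-form. The harmonic metric minimizes $\|\Phi\|^2_{L^2}$, and we call the minimum $\mu$. For this metric $\Phi=\phi+\phi^*$, with $\phi$ a Higgs field.

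We recall the following facts from \cite{Hi,Si1,Ko}. The construction identifies $\MB$ with a nonsingular quasi-projective moduli space $\MD$ of equivariant, or parabolic, Higgs bundles. The $L^2$-metric on the underlying manifold $\M$ is hyperk\"ahler. We scale it so that its K\"ahler form on $\MB$ is $\omega=dd^c\mu$. The Hitchin map
\[
h=(\tr\phi,\dots,\tr\phi^n):\MD\longrightarrow\A=\bigoplus_{i=1}^nH^0(X,K_X^i)^\Gamma
\]
is proper. It intertwines the scaling of $\phi$ with the action $t\cdot a=(t^ia_i)$.

Let $|\cdot|$ be the maximum norm in a system of real linear coordinates on $\A$ adapted to the direct sum. Put $\|a\|=\max|a_i|^{1/i}$ and $h_t=t^{-1}\cdot h$. Simpson's estimate (see \cite[\S2.1]{Mo}) reads
\begin{equation}\label{simp}
\sup_X|\Phi|\lesssim1+\|h\|.
\end{equation}
The next statement is proved in the Appendix.

\begin{proposition}\label{geom}
Fix $C>0$. On the region $\|h\|\le Ct$ of $\M$, the sectional curvatures are $O(\Lambda^2)$, the injectivity radius is $\gtrsim\Lambda^{-1}$, and $|dh_t|\lesssim t^{-1}$.
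\end{proposition}

\subsubsection{Real loci}
\begin{definition}\label{adm}
A closed nonsingular subvariety $Z\subseteq\MB$ of pure dimension is \emph{admissible} if it is totally geodesic, stable under scaling by $t>0$, and semialgebraic as a subset of $\MD$.
\end{definition}

Let $\sigma$ be an antiholomorphic involution of $\mathcal C$ with $c_{\sigma(p)}=c_p$. The algebraic involution $E\mapsto\sigma^*E^\vee$ of $\MB$ carries harmonic metrics to harmonic metrics, and is an isometry. On $\MD$ it is the real algebraic structure $(E,\phi)\mapsto(\sigma^*\bar E,-\sigma^*\bar\phi)$, which commutes with real scaling. Thus its fixed locus $\M^\sigma$ is admissible.

From now on $Z$ is admissible of complex dimension $d$. Except in Lemma \ref{crofton} and the Appendix, inverse images under $h$ and $h_t$ are taken in $Z$.

\subsection{The Hitchin map near the boundary}\label{bdry}

Let $g_1,\dots,g_N$ generate the ring of functions on the $\GL_n$-character variety $\MB(X)$ of $X$, which is normal and irreducible \cite{Si2}. Put $R=1+\max\log^+|g_i|$. The \emph{logarithmic compactification} of $\MB(X)$ adds the limits at infinity of the families of numbers $|f|^{1/R}$, where $f$ runs over all regular functions.

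\begin{theorem}[{\cite[Theorem B(1)]{HS}}]\label{hs}
The map $R^{-1}\cdot h$ extends continuously to the logarithmic compactification, and the extension has no zero on the boundary.
\end{theorem}

We pull $R$ back to $Z$. It is comparable with $1+\|h\|$, hence proper.

Let $\bar Z$ be a nonsingular projective compactification whose boundary $D=\bigcup_{i\in I}D_i$ has simple normal crossings. We obtain it from the closure of an affine embedding by blowing up centres in the boundary, so $D$ supports an ample divisor. For $J\subseteq I$ put $D_J=\bigcap_{i\in J}D_i$, with $D_\emptyset=\bar Z$, and let
\[
\Sigma=\bigcup_{D_J\neq\emptyset}\R_{\ge0}^J\subseteq\R^I.
\]
Let $\tilde Z$ be the real oriented blow-up of the $D_i$, and $\tilde D_J$ its closed face over $D_J$. Choose compatible collars of the faces, with coordinates $y_i\in[0,1]$ extended by $1$, and put $\ell_i=-\log y_i$. This defines a proper map $\ell:Z\to\Sigma$ and a homeomorphism over $\Sigma$
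\begin{equation}\label{collar}
Z\simeq\bigcup_J\tilde D_J\times\R_{\ge0}^J\subseteq\tilde Z\times\Sigma.
\end{equation}

\begin{proposition}\label{approx}
Given a compact set $Q\subset\A$ and $\delta>0$, one can choose $\bar Z$ and $\eta>0$ so that
\[
h_t(z)\in Q,\quad|\ell(z)-\ell(z')|\le\eta t\quad\Longrightarrow\quad|h_t(z)-h_t(z')|\le\delta.
\]
\end{proposition}

\begin{proof}
Fix a small $\delta'>0$. By Theorem \ref{hs} and compactness, there are finitely many functions $f_i$ and an $\eta'>0$ with the following property. At two points where $R$ is large and the values of each $|f_i|^{1/R}$ differ by at most $\eta'$, the values of $R^{-1}\cdot h$ differ by at most $\delta'$. Choose an integer $k$ with $e^{-k}<\eta'/4$.

After blowing up in the boundary, the functions $1,g_1,\dots,g_N$ generate an invertible fractional ideal $\mathcal O(G)$. The fractional ideals $f_i\mathcal O+\mathcal O(-kG)$ are trivial on $Z$, so we can make them invertible too. Then $R$ and $\log\max(|f_i|,e^{-kR})$ are linear functions of $\ell$, up to bounded errors.

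Fix a small $\ep>0$, and take $\eta$ much smaller. If $R(z)\le\ep t$, then $h_t(z)$ and $h_t(z')$ are both within $\delta/2$ of zero. Otherwise $\ep t\le R(z)\lesssim t$, the ratio $R(z')/R(z)$ is close to $1$, and the values of $|f_i|^{1/R}$ differ by at most $\eta'$. The claim follows if $\delta'$ was small enough in terms of $Q$ and $\delta$.
\end{proof}

\subsection{Perverse filtration}\label{perv}

\subsubsection{Definition and duality}
We use bounded semialgebraically constructible complexes on the real vector space $\A$. For $w\in\mathbb Z$ put
\[
p_w(s)=\left\lfloor\frac{w+d-s}2\right\rfloor.
\]
Take a triangulation adapted to a complex $F$, and write $i_e$ for the inclusion of an open simplex $e$. We say that
\begin{align*}
F\in\mathcal D^{\le w}&\quad\text{if }\ \mathcal H^i(i_e^*F)=0\ \text{ for all $e$ and } i>p_w(\dim e),\\
F\in\mathcal D^{>w}&\quad\text{if }\ \mathcal H^i(i_e^!F)=0\ \text{ for all $e$ and } i\le p_w(\dim e).
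\end{align*}
Each pair is a $t$-structure \cite[\S10.2]{KS}, with truncations $\tau_{\le w}$ and $\tau_{>w}$. Up to renumbering, their family is the self-dual $t$-structure of \cite{Ka}.

Put $K=Rh_*\Q_Z$ and
\[
P_wH^j(Z)={\rm Im}\{H^j(\A,\tau_{\le w}K)\to H^j(Z)\},
\]
and define $P_wH^j_c(Z)$ likewise. For $Z=\M$, both $P_{2k}$ and $P_{2k+1}$ are the $k$-th step of the filtration in \cite{dCHM}.

Verdier duality followed by the shift $[-2d]$ fixes $K$ and exchanges $\mathcal D^{\le w}$ with $\mathcal D^{>2d-w-1}$. This gives the first of the following equalities; the second is Poincar\'e duality in mixed Hodge theory:
\begin{equation}\label{dual}
P_wH^j=(P_{2d-w-1}H_c^{2d-j})^\perp,\qquad W_wH^j=(W_{2d-w-1}H_c^{2d-j})^\perp.
\end{equation}

\subsubsection{A geometric description}
Let $B=\{\|a\|\le1\}\subset\A$. Fix a semialgebraic triangulation $T$ of $(B,\partial B)$, adapted to all truncations of $K$, such that $h:Z\to\A$ is semialgebraically trivial over each open simplex \cite[Ch.~9]{BCR}. For an open simplex $e$ of the barycentric subdivision $T'$, let $s(e)$ be the dimension of the open simplex of $T$ containing $e$.

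For a complex $F$, let $F^+=F|_B$, and let $F^-$ be the extension by zero of $F|_{B\setminus\partial B}$. The complex $K$ and its truncations are constant along the rays of the scaling action. For such $F$,
\[
H^*(B,F^+)=H^*(\A,F),\qquad H^*(B,F^-)=H^*_c(\A,F).
\]

The general linear sections used in \cite{dCHM} are replaced here by a version of the basic sets of Goresky and MacPherson \cite{GM}. Given $j$ and $w$, put
\[
\nu(s)=\max\{0,\min\{s+1,\,j-p_w(s)\}\}\qquad(s\ge-1).
\]
This function starts at $0$ and has increments $0$ or $1$. Let $Y_{j,w}$ be the full subcomplex of $T'$ spanned by the barycentres of the simplices whose dimension $s$ satisfies $\nu(s)>\nu(s-1)$. Let $Y'_{j,w}$ be the full subcomplex on the remaining vertices. Counting the vertices of a simplex $e$, we find
\begin{align}
\dim e&\le\nu(s(e))-1<j-p_w(s(e))&&\text{for }e\subset Y_{j,w},\label{Y}\\
\dim e&\le s(e)-\nu(s(e))\le s(e)-j+p_w(s(e))&&\text{for }e\subset Y'_{j,w}.\label{Yp}
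\end{align}
A jump of $\nu$ remains a jump when $j$ increases, so $Y_{j,w}\subseteq Y_{j+1,w}$.

\begin{lemma}\label{skel}
Let $Y=Y_{j,w}$ and $L=\tau_{>w}K$. Then $H^j(Y,(\tau_{\le w}K)^\pm)=0$, and $H^j(B,L^\pm)\to H^j(Y,L^\pm)$ is injective. Consequently $P_w$ is the kernel of $H^j(B,K^\pm)\to H^j(Y,K^\pm)$.
\end{lemma}

\begin{proof}
The vanishing follows from (\ref{Y}) by filtering $Y$ by simplices.

Put $Y'=Y'_{j,w}$. The set $B\setminus Y'$ is the open star of the full subcomplex $Y$, and has the same cohomology as $Y$ with constructible coefficients. It thus suffices to show that $H^j_{Y'}(B,L^\pm)=0$. Since $L$ is constant along rays, $i_{\partial B}^!L^+=0$ and $i_{\partial B}^!L^-\simeq i^!_{\partial B}L$. Hence $L^\pm$ satisfies the costalk conditions of $\mathcal D^{>w}$ on the simplices of $T$. For $e\subset Y'$, the complex $i_e^!L^\pm$ therefore lies in degrees $>p_w(s(e))+s(e)-\dim e$. This number is at least $j$, by (\ref{Yp}).
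\end{proof}

\section{Weights on the cohomology of the fibres}

\subsection{Statement of Theorem \ref{key}}
Let $\mathcal Y$ be the finite set of subcomplexes of the third barycentric subdivision of $T$. For $Y_1\subseteq Y$ in $\mathcal Y$, put $\bH^*(Y,Y_1)=H^*(h^{-1}Y,h^{-1}Y_1)$.

\begin{theorem}\label{key}
The groups $\bH^*(Y,Y_1)$ admit mixed Hodge structures with the following properties.
\begin{enumerate}
\item Restriction maps, connecting maps of triples and cup products are morphisms.
\item On $\bH^*(B)=H^*(Z)$ and $\bH^*(B,\partial B)=H^*_c(Z)$, they are Deligne's structures.
\item If $\{b\}\in\mathcal Y$ lies in an open $s$-simplex of $T$, then the weights of $\bH^j(\{b\})$ are at least $2j-d+s$.
\end{enumerate}
\end{theorem}

We construct the structures in \S\ref{constr}. Part 3 is deduced in \S\ref{end} from the estimates of \S\ref{upper} and \S\ref{lower}, which concern the open sets
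\[
Z_t(b,r)=\{z\in Z:\ |h_t(z)-b|<r\}.
\]

\subsection{Construction of the weights}\label{constr}
Let $Y^\ep$ denote the closed $\ep$-neighbourhood of $Y$ in $\A$. By semialgebraicity there is $\delta>0$ such that $h^{-1}Y\subseteq h^{-1}Y^\ep$ is a homotopy equivalence for all $Y\in\mathcal Y$ and $\ep\le4\delta$. Apply Proposition \ref{approx} with this $\delta$ and $Q=B^{4\delta}$. Triangulate a large compact part of $\Sigma$, compatibly with its cones, with mesh less than $\eta$. For a simplex $e$, let $J(e)$ be the set of coordinates which do not vanish identically on $e$.

Let $V$ be a subcomplex. By (\ref{collar}), the space $\ell^{-1}(tV)$ is homeomorphic to $\bigcup_{e\subset V}\tilde D_{J(e)}\times e$, which does not depend on $t$. Call its cohomology $H^*[V]$. Cover $V$ by the open stars of its vertices. The inverse image of the open star of $e$ retracts to $\tilde D_{J(e)}$.

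The cohomology of $\tilde D_J$ is computed by $\Omega^\bullet_{\bar Z}(\log D)\otimes\mathcal O_{D_J}$. With its usual filtrations this is a cohomological mixed Hodge complex, since
\[
{\rm Gr}^W_l=\bigoplus_{|J'|=l}\Omega^{\bullet-l}_{D_{J\cup J'}}.
\]
Deligne's simplicial construction \cite[III, \S8.1]{De}, applied to the \v Cech complex of the cover, gives mixed Hodge structures on $H^*[V]$ and on the relative groups $H^*[V,V']$. Restrictions and connecting maps are morphisms. So are cup products, because the Alexander--Whitney product respects both filtrations.

For $Y\in\mathcal Y$ and $i=1,3$, let $V_i(Y)$ be the union of the closed simplices which meet $t^{-1}\ell(h_t^{-1}Y^{i\delta})$. It may depend on $t$, but there are only finitely many subcomplexes. By Proposition \ref{approx},
\begin{equation}\label{sand}
h_t^{-1}Y^{i\delta}\subseteq\ell^{-1}(tV_i(Y))\subseteq h_t^{-1}Y^{(i+1)\delta}.
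\end{equation}
Scaling identifies $h_t^{-1}Y$ with $h^{-1}Y$. By the choice of $\delta$, restriction therefore factors as
\[
H^*[V_3(Y),V_3(Y_1)]\twoheadrightarrow\bH^*(Y,Y_1)\hookrightarrow H^*[V_1(Y),V_1(Y_1)].
\]
As the image of a morphism, the middle group acquires a mixed Hodge structure, for each large $t$. The assignment $Y\mapsto V_3(Y)$ preserves inclusions and unions, so part 1 of Theorem \ref{key} holds.

The restriction $H^*(Z)\to H^*[V]$ is a morphism by construction. If $V'$ avoids the origin, as $V_3(\partial B)$ does for small $\delta$, then $D_{J(e)}\subseteq D$ for every $e\subset V'$. Pulling back first to the pair of simplicial varieties formed by the $D_{J(e)}$, and then to the $\tilde D_{J(e)}$, gives a morphism
\[
H^*_c(Z)=H^*(\bar Z,D)\longrightarrow H^*[V,V'].
\]
These maps induce the identifications in part 2, which is thus proved.

\subsection{The upper bound estimate}\label{upper}

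\begin{proposition}\label{up}
Fix $b\in B$, $r>0$, a subcomplex $V$ and a class $\alpha\in W_wH^j[V]$. Whenever $Z_t(b,4r)\subseteq\ell^{-1}(tV)$, the class $\alpha$ is represented on $Z_t(b,r)$ by a form $\xi$, closed and coclosed for the Hitchin metric, with
\[
\|\xi\|^2_{L^2}\lesssim t^{\,d-2j+w}.
\]
\end{proposition}

We first find a small representative for a metric adapted to $\bar Z$. We then change the K\"ahler potential near the fibre to reach the Hitchin metric.

Put $\rho=\frac12\log(1+\sum|g_i|^2)=R+O(1)$. Choose $C_1$ such that $\rho\le C_1t/2$ on $Z_t(b,4r)$, and let $\Omega_t=\{\rho\le C_1t\}\subset Z$. By (\ref{simp}), we have $\sup_X|\Phi|\lesssim t$ and $\mu\lesssim t^2$ on this compact set.

\subsubsection{A model metric}
Let $x_i\ge0$ be minus the logarithm of the norm of the canonical section of $\mathcal O(D_i)$. Since $D$ supports an ample divisor, we can choose the norms and constants $a_i$ so that $dd^c\sum a_ix_i$ is a K\"ahler form $\omega_{\bar Z}$ on $\bar Z$. The forms $dd^cx_i$ extend smoothly to $\bar Z$, and $x_i\lesssim t$ on $\Omega_t$. Hence, for $C$ large, the function $\psi_0=Ct\sum a_ix_i+\sum x_i^2$ satisfies
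\begin{equation}\label{model}
|\psi_0|\lesssim t^2,\qquad dd^c\psi_0\ge t\,\omega_{\bar Z}+\sum dx_i\wedge d^cx_i\qquad\text{on }\Omega_t.
\end{equation}

\begin{lemma}\label{rep}
On $Z_t(b,4r)$, the class $\alpha$ is represented by a closed real $L^\infty$ form $\xi_0$ whose pointwise norm for $dd^c\psi_0$ is $O(t^{-j+w/2})$.
\end{lemma}

\begin{proof}
The complex $\Omega^\bullet_{\bar Z}(\log D)\otimes\mathcal O_{D_J}$ is $W$-filtered quasi-isomorphic to the complex of germs along $D_J$ of smooth forms with logarithmic poles. By the definition of the weight filtration on a simplicial complex, $\alpha$ is represented by a cocycle $(\eta_e)_{e\subset V}$ of the following kind. For $e$ of dimension $p$, the form $\eta_e$ is defined near $D_{J(e)}$, has degree $j-p$, and involves at most $w-j+p$ logarithmic differentials.

Take a Lipschitz partition of unity on $V$ with compact supports in the open stars of the vertices, and let $\theta_e$ be the associated Whitney $p$-forms. On the support of $(\ell/t)^*\theta_e$ we have $\ell_i\gtrsim t$ for $i\in J(e)$, so that $\eta_e$ is defined there. The \v Cech--de Rham formula represents $\alpha$ by
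\[
\sum_e(\ell/t)^*\theta_e\wedge\eta_e,
\]
and we let $\xi_0$ be its real part. By (\ref{model}), logarithmic differentials and the $d\ell_i$ have norm $O(1)$, while smooth $1$-forms on $\bar Z$ have norm $O(t^{-1/2})$. A term with $l\le w-j+p$ logarithmic differentials has norm $\lesssim t^{-p}t^{-(j-p-l)/2}\le t^{-j+w/2}$.
\end{proof}

We also need an inequality of Chern--Levine--Nirenberg type. If $u$ is smooth and psh on $\Omega_t$, with $|u|\lesssim t^2$, then
\begin{equation}\label{cln}
\int_{\rho\le C_1t/2}(dd^cu)^d\lesssim t^d.
\end{equation}
Indeed, take a regularized maximum of $u$ and $C_2t(\rho-3C_1t/4)$, with $C_2$ large. It equals $u$ where $\rho\le C_1t/2$, and equals the second function near $\partial\Omega_t$. By Stokes' theorem the integral is at most $(C_2t)^d\int_Z(dd^c\rho)^d$, and the last integral is finite.

\subsubsection{Changing the K\"ahler potential}
The next lemma is a local counterpart, for forms, of the first variation of eigenvalues in a K\"ahler class computed in \cite{AJK}. Its point is that no derivative of the potential enters the bound.

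\begin{lemma}\label{change}
Let $\omega_0$ and $\omega_1=\omega_0+dd^c\varphi$ be K\"ahler forms on a manifold, with $\varphi$ smooth and compactly supported. Let $\chi$ be a compactly supported Lipschitz function with values in $[0,1]$, equal to $1$ near ${\rm supp}\,\varphi$, with $|d\chi|_{\omega_0}\le\kappa$. Then every closed real $L^2$ form $\xi$ is cohomologous to a form $\xi_1$, closed and coclosed for $\omega_1$, with
\[
\|\xi_1\|^2_{\omega_1}\le\exp(C\kappa^2\sup|\varphi|)\,\|\xi\|^2_{\omega_0},
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Put $\omega_\lambda=\omega_0+\lambda\,dd^c\varphi$ for $0\le\lambda\le1$. Let $\xi_\lambda$ minimize the $\omega_\lambda$-norm on $\xi+\overline{dC_c^\infty}$, and put $m(\lambda)=\|\xi_\lambda\|^2_{\omega_\lambda}$. The form $\xi_\lambda$ is closed and coclosed, hence smooth, and is cohomologous to $\xi$. The function $m$ is continuous. Its upper right derivative is at most the first variation of $\|\xi_\lambda\|^2$ with the form held fixed.

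The variation of the metric is $\Hess\varphi+\Hess\varphi(J\cdot,J\cdot)$, where $J$ is the complex structure. Let $q(\eta)$ be the variation of $\|\eta\|^2$ in the direction $\Hess\varphi$. The variation we need is $q(\xi_\lambda)+q(J\xi_\lambda)$. Since $2\Hess\varphi$ is the Lie derivative of the metric along ${\rm grad}\,\varphi$, we have
\begin{align*}
q(\eta)&=-\langle\mathcal L_{{\rm grad}\,\varphi}\eta,\eta\rangle
=-\langle d\eta,d\varphi\wedge\eta\rangle-\langle\eta,d\varphi\wedge d^*\eta\rangle\\
&=\int\varphi\,\bigl(|d\eta|^2-|d^*\eta|^2-(d^*d\eta,\eta)+(dd^*\eta,\eta)\bigr).
\end{align*}
In particular $q(\xi_\lambda)=0$.

By the K\"ahler identities, $\eta=J\xi_\lambda$ is annihilated by the Laplacian, and so are $d\eta$ and $d^*\eta$. If $\Delta\zeta=0$ and $f$ is a compactly supported Lipschitz function, integration by parts gives
\[
\|f(d+d^*)\zeta\|\le2\,\bigl\||df|\,\zeta\bigr\|.
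\]
Apply this to $\eta$ with $f=\chi$, and then to $d\eta$ and $d^*\eta$ with $f=\max(2\chi-1,0)$. The metrics $\omega_\lambda$ agree where $d\chi\ne0$. On ${\rm supp}\,\varphi$, therefore, $d\eta$ and $d^*\eta$ have $L^2$-norm $O(\kappa\|\eta\|)$, while $d^*d\eta$ and $dd^*\eta$ have $L^2$-norm $O(\kappa^2\|\eta\|)$. It follows that $|q(\eta)|\le C\kappa^2\sup|\varphi|\;m(\lambda)$, and Gronwall's inequality concludes the proof.
\end{proof}

\subsubsection{Potentials which single out a fibre}
Functions of $h$ need not be psh on $\MB$. We get around this by perturbing the energy before minimizing it.

\begin{lemma}\label{peak}
For each small $\ep>0$ there is a smooth psh function $\psi$ on $Z$, depending on $t$, such that
\[
\psi=\mu+\ep t^2\,|h_t-b|+O(\ep^2t^2)\qquad\text{on }\Omega_t.
\]
The implied constant is independent of $\ep$.
\end{lemma}

\begin{proof}
Let $g$ be a real linear form on $\A$. We may write $g(a)={\rm Re}\sum_i\int_Xa_i\beta_i$, with $\beta_i$ a smooth section of $K_X^{1-i}\otimes\bar K_X$. Cut off the corresponding polynomial in $\Phi$ outside a large ball. This gives a smooth, compactly supported, ${\rm U}(n)$-invariant function $F$ on the bundle of Hermitian matrix-valued $1$-forms, such that $\int_XF(\Phi/t)=g(h_t)$ for the harmonic metrics of the points of $\Omega_t$. Define
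\[
\mu_g(E,\nabla)=\inf_k\int_X\bigl(|\Phi_k|^2+\ep t^2F(\Phi_k/t)\bigr),
\]
where $k$ runs over all Hermitian metrics on $E$. For small $\ep$ the integrand is convex in $\Phi_k$.

\smallskip\noindent\emph{Step 1: $\mu_g$ is psh.} This is a form of Kiselman's minimum principle \cite{Ki}. The function is upper semicontinuous, being locally an infimum of continuous functions. Represent a small holomorphic disc in $Z$ by a holomorphic family $\nabla_\zeta$, $|\zeta|\le1$, of flat connections on a fixed Hermitian bundle.

Choose metrics $k_\zeta$, depending smoothly on $\zeta$ in the unit circle, whose average perturbed energy is at most slightly larger than the average of $\mu_g$. To do so, take nearly minimizing metrics which are constant on finitely many arcs, and interpolate linearly on arbitrarily short arcs between them. The factorization of smooth loops \cite[Theorem 8.1.1]{PS}, applied at each point of $X$, gives $k_\zeta=G_\zeta^*G_\zeta$. Here $G_\zeta$ is a family of smooth bundle automorphisms, holomorphic in the disc.

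The family $G_\zeta\nabla_\zeta G_\zeta^{-1}$ is holomorphic. Its Hermitian part at $\zeta=0$ is thus the average of its Hermitian parts on the circle. Convexity now gives the sub-mean value inequality for $\mu_g$.

\smallskip\noindent\emph{Step 2: the energy grows quadratically away from its minimum.} Take the harmonic metric as reference, and write another metric as $e^{2v}$ with $v$ Hermitian. The Hermitian part of $e^v\nabla e^{-v}$ is
\[
\Phi'=\cosh(\ad v)\Phi-\frac{\sinh(\ad v)}{\ad v}\nabla^uv.
\]
On the eigenspace where $(\ad v)^2=\lambda^2$, the components satisfy
\begin{align*}
|\Phi'|^2-|\Phi|^2+2(\Phi,\nabla^uv)
&=|\Phi'|^2+(2\lambda\coth\lambda-1)|\Phi|^2-\frac{2\lambda}{\sinh\lambda}(\Phi,\Phi')\\
&\ge\tfrac12|\Phi'-\Phi|^2,
\end{align*}
because $\lambda\coth\lambda\ge1$ and $0<\lambda/\sinh\lambda\le1$. Harmonicity says that $\int_X(\Phi,\nabla^uv)=0$. Hence $\|\Phi'\|^2\ge\mu+\frac12\|\Phi'-\Phi\|^2$.

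\smallskip\noindent\emph{Step 3: conclusion.} Replacing $\Phi$ by $\Phi'$ changes the perturbation term by $O(\ep t\|\Phi'-\Phi\|)$. Step 2 therefore gives
\[
\mu_g=\mu+\ep t^2g(h_t)+O(\ep^2t^2)\qquad\text{on }\Omega_t.
\]
Take the maximum of the functions $\mu_g-\ep t^2g(b)$, as $g$ runs over the coordinates of $\A$ and their negatives. It is psh and satisfies the required estimate. Since $Z$ is Stein, it is a decreasing limit of smooth psh functions \cite[Theorem 5.5]{FN}. As $\mu+\ep t^2|h_t-b|$ is continuous and $\Omega_t$ is compact, one of these satisfies the same estimate.
\end{proof}

\subsubsection{Proof of Proposition \ref{up}}
Put $u_0=\mu+\psi+\ep'\psi_0$. Fix first $\ep$, and then $\ep'>0$, so small that
\[
\bigl|u_0-2\mu-\ep t^2|h_t-b|\bigr|\le\ep t^2r/4\qquad\text{on }\Omega_t.
\]
Let $u_1$ be a regularized maximum of $u_0$ and $2\mu+\frac32\ep t^2r$. Both $u_0$ and $u_1$ are smooth and strictly psh. On $Z_t(b,r)$ we have $dd^cu_1=2\omega$. The difference $\varphi=u_1-u_0$ is $O(t^2)$ and has compact support in $Z_t(b,2r)$.

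Since $dd^cu_0\ge\ep'dd^c\psi_0$, Lemma \ref{rep} and (\ref{cln}) show that the squared $L^2$-norm of $\xi_0$ on $Z_t(b,4r)$, for the metric $dd^cu_0$, is $O(t^{d-2j+w})$.

Let $\chi$ be a cutoff function of $|h_t-b|$, equal to $1$ up to $2r$ and to $0$ beyond $3r$. Since $dd^cu_0\ge\omega$, Proposition \ref{geom} gives $|d\chi|\lesssim t^{-1}$. The exponent in Lemma \ref{change} is thus bounded independently of $t$, and that lemma, applied on $Z_t(b,4r)$, provides the required form. \qed

\subsection{The lower bound estimate}\label{lower}

\begin{proposition}\label{low}
Let $b$ lie in an open $s$-simplex of $T$, let $r>0$, and let $\gamma$ be an integral $j$-cycle in $h^{-1}(b)$. Every closed and coclosed $j$-form $\xi$ on $Z_t(b,r)$ satisfies
\[
\|\xi\|_{L^2}^2\gtrsim t^s\Lambda^{-2j-2d}\Bigl|\int_{t\cdot\gamma}\xi\Bigr|^2.
\]
\end{proposition}

Scaling preserves the volume of a compact complex subvariety of $\MD$. We use this to control real cycles through their complexifications.

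\begin{lemma}\label{crofton}
Let $\gamma$ vary in a semialgebraic family of subsets of dimension $\le j$ of the fibres of $\MD\to\A$ over $B$. Then the $j$-dimensional volume of $t\cdot\gamma$ is $O(\Lambda^j)$, uniformly in $\gamma$.
\end{lemma}

\begin{proof}
Embed $\M$ diagonally in the K\"ahler manifold $\MD\times\overline{\MD}$, where the bar denotes the conjugate variety, and call the K\"ahler form $\varpi$. The diagonal is the real locus; it is totally geodesic and Lagrangian. The Zariski closure of $\gamma$ in the product is projective of dimension $\le j$. Let $S$ be the union of its $j$-dimensional components. The varieties $S$ have bounded degree and lie in a fixed compact set, so $\int_{t\cdot S}\varpi^j=\int_S\varpi^j$ is bounded.

Let $u$ be the distance to the diagonal. By Proposition \ref{geom} and Jacobi field comparison, there is $r_0$, comparable with $\Lambda^{-1}$, such that near $t\cdot S$ the function $u^2$ is smooth for $u<r_0$, and $\Hess u\ge-C\Lambda$ for $0<u<r_0$. Choose a smooth function $\theta$ which is the identity on $[0,r_0/4]$ and is constant beyond $r_0/2$, with $0\le\theta'\le1$ and $|\theta''|\lesssim\Lambda$. For a constant $C'$ independent of $\ep$, the form
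\[
\varpi_\ep=C'\Lambda\varpi+dd^c\theta\bigl(\sqrt{u^2+\ep^2}\bigr)
\]
is nonnegative. By Stokes' theorem, $\int_{t\cdot S}\varpi_\ep^j=O(\Lambda^j)$.

Now fix $t$ and let $\ep\to0$. Outside a subset of dimension $<j$, the set $t\cdot\gamma$ is open in the smooth real locus of $t\cdot S$. At such a point, magnification by $1/\ep$ makes the pair converge to $(\C^j,\R^j)$, and $u$ to $|{\rm Im}\,z|$. The form $(dd^c\sqrt{|{\rm Im}\,z|^2+1})^j$ is strictly positive. Integrating over the normal $\ep$-discs, we conclude that $\liminf_\ep\int_{t\cdot S}\varpi_\ep^j\ge c\,{\rm vol}(t\cdot\gamma)$, with $c>0$ depending only on $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{low}]
We may take $\gamma$ semialgebraic. Triviality over the simplex gives a semialgebraic family of cycles $\gamma_{b'}\subseteq h^{-1}(b')$, for $b'$ near $b$ in the simplex. They have the same multiplicities as $\gamma$, and $t\cdot\gamma_{b'}$ is homologous to $t\cdot\gamma$ in $Z_t(b,r/2)$.

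Choose $\gtrsim t^s$ such points $b'$ at mutual distances at least $C/t$. For $C$ large, the bound $|dh_t|\lesssim t^{-1}$ shows that the unit neighbourhoods of the cycles $t\cdot\gamma_{b'}$ in $Z$ are disjoint and contained in $Z_t(b,r)$. On one of these neighbourhoods, $\int|\xi|^2\lesssim t^{-s}\|\xi\|^2$.

Since $Z$ is totally geodesic, it inherits the curvature and injectivity radius bounds of Proposition \ref{geom}. The Bochner formula and the mean value inequality, on balls of radius comparable with $\Lambda^{-1}$, give $|\xi|^2\lesssim\Lambda^{2d}t^{-s}\|\xi\|^2$ along the chosen cycle. That cycle has volume $O(\Lambda^j)$ by Lemma \ref{crofton}, and the result follows.
\end{proof}

\subsection{End of the proof of Theorem \ref{key}}\label{end}
Let $b$ be as in part 3, and suppose that $w<2j-d+s$. Put $V=V_3(\{b\})$ and $4r=3\delta$, so that $Z_t(b,4r)\subseteq\ell^{-1}(tV)$ by (\ref{sand}). Let $\alpha\in W_wH^j[V]$ be an integral class, and $\gamma$ an integral $j$-cycle in $h^{-1}(b)$. Propositions \ref{up} and \ref{low} give
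\[
|\langle\alpha,t\cdot\gamma\rangle|^2\lesssim\Lambda^{2j+2d}\,t^{\,d-s-2j+w}\le\Lambda^{2j+2d}\,t^{-1}.
\]
The pairing is an integer, so it vanishes for large $t$.

There are finitely many $b$ and finitely many possible $V$, and it suffices to let $\alpha$ and $\gamma$ run over finite spanning sets. We can thus fix one $t$ for which all these pairings vanish, and we use the mixed Hodge structures defined by this $t$. Since $W_w\bH^j(\{b\})$ is the image of $W_wH^j[V]$, it is zero. \qed

\section{W=P}

\subsection{The equality of the filtrations}

\begin{lemma}\label{cells}
Let $Y_1\subseteq Y$ be subcomplexes of $T'$. The weights of $\bH^j(Y,Y_1)$ are at least
\[
\min_{e\subset Y}\ \{2(j-\dim e)-d+s(e)\}.
\]
\end{lemma}

\begin{proof}
By the exact sequences of triples and excision, it suffices to treat $\bH^j(\bar e,\partial e)$ for an open simplex $e$ of dimension $k$. Choose an open $k$-simplex $e_0$ of the third subdivision with $\bar e_0\subset e$. As $h$ is trivial over $e$, the restrictions
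\[
\bH^j(\bar e,\partial e)\longleftarrow\bH^j(\bar e,\bar e\setminus e_0)\longrightarrow\bH^j(\bar e_0,\partial e_0)
\]
are isomorphisms. If $e_1$ is a facet of $e_0$, a connecting map and excision give
\[
\bH^j(\bar e_0,\partial e_0)\simeq\bH^{j-1}(\partial e_0,\partial e_0\setminus e_1)\simeq\bH^{j-1}(\bar e_1,\partial e_1).
\]
After $k$ steps we reach $\bH^{j-k}(\{b\})$ with $b\in e$. All these maps are morphisms of mixed Hodge structures, so part 3 of Theorem \ref{key} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Y=Y_{j,w}$. For $e\subset Y$, the inequality (\ref{Y}) says that $2(j-\dim e)-d+s(e)>w$. By Lemma \ref{cells},
\begin{equation}\label{high}
W_w\bH^j(Y)=0,\qquad W_w\bH^j(Y,Y\cap\partial B)=0.
\end{equation}
Hence $W_wH^j(Z)$ and $W_wH^j_c(Z)$ restrict to zero over $Y$. Lemma \ref{skel} gives $W_w\subseteq P_w$, for all $j$ and $w$, both with and without compact supports. By (\ref{dual}), taking orthogonal complements gives the reverse inclusions.
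\end{proof}

\subsection{Degeneration of the spectral sequence}

\begin{proof}[Proof of Theorem \ref{deg}]
Put $Y=Y_{j,w}$, $Y_+=Y_{j+1,w}$ and $Y_+'=Y'_{j+1,w}$.

We first show that $\bH^{j+1}(B,Y_+)$ has weights $\le w$. Let $N$ and $N'$ be the closed stars of $Y_+$ and $Y'_+$ in the second barycentric subdivision of $T$. They cover $B$ and meet along their common frontier. There are isomorphisms of mixed Hodge structures
\begin{align*}
\bH^{j+1}(B,Y_+)&\simeq\bH^{j+1}(N',N\cap N'),\\
\bH^{2d-j-1}(Y'_+,Y'_+\cap\partial B)&\simeq\bH^{2d-j-1}(N',N'\cap\partial B).
\end{align*}
Cup product and excision pair the groups on the right into $\bH^{2d}(B,N\cup\partial B)$, which maps to $H^{2d}_c(Z)$ and then to $\Q(-d)$. By Poincar\'e duality this pairing is perfect. By Lemma \ref{cells} and (\ref{Yp}), the weights of the second group are at least
\[
\min_s\,\{2(2d-s-p_w(s))-d+s\}\ge2d-w.
\]
This proves the assertion.

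Put $L=\tau_{>w}K$. By the long exact sequence of the truncation triangle, it is enough to show that $H^j(B,K)\to H^j(B,L)$ is onto for every $j$. Let $\lambda\in H^j(B,L)$. Lemma \ref{skel} gives $H^{j+1}(Y_+,\tau_{\le w}K)=0$, so $\lambda|_{Y_+}$ lifts to a class $\beta\in\bH^j(Y_+)$.

The connecting map $\bH^j(Y_+)\to\bH^{j+1}(B,Y_+)$ is strict, and its target has weights $\le w$. Hence some $\beta'\in W_w\bH^j(Y_+)$ has the same image as $\beta$, and $\beta-\beta'$ extends to a class $\alpha\in\bH^j(B)$. By (\ref{high}), $\beta'$ vanishes over $Y$. Thus the image of $\alpha$ agrees with $\lambda$ in $H^j(Y,L)$. By Lemma \ref{skel} they agree in $H^j(B,L)$.
\end{proof}

\subsection{Consequences and an example}

\begin{corollary}
Let $Z=\M^\sigma$.
\begin{enumerate}
\item The perverse filtration satisfies $P_w\cup P_{w'}\subseteq P_{w+w'}$, and $P_wH^j(Z)=0$ for $w<j$. It is unchanged under deformations of the real curve.
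\item A class in $H^j(Z)$ has weight less than $2j$ if and only if it vanishes on $h^{-1}(b)$ for all $b$ outside a semialgebraic set of dimension less than $d$.
\end{enumerate}
\end{corollary}

\begin{proof}
The properties in part 1 hold for $W$. For part 2, note that the real Hitchin map has image of dimension at most $d$; this also follows from Theorem \ref{key}, applied to the class $1$. The intersection of $Y_{j,2j-1}$ with the $d$-skeleton of $T$ consists of the barycentres of the $d$-simplices. Now apply Lemma \ref{skel} and Theorem \ref{main}.
\end{proof}

\begin{example}\label{ex}
Let $\mathcal C$ be a sphere with four cone points on the equator, and let $\sigma$ be the reflection in the equator. Take $n=2$ and generic classes of determinant one. Then $\MB$ is a nonsingular Fricke cubic
\[
x^2+y^2+z^2+xyz-\theta_1x-\theta_2y-\theta_3z+\theta_4=0,
\]
and the involution exchanges the two roots $z$. Its fixed locus is the curve
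\[
(xy-\theta_3)^2=4(x^2+y^2-\theta_1x-\theta_2y+\theta_4),
\]
of genus one with four punctures. Thus ${\rm Gr}^W_1H^1$ has dimension two. The real Hitchin map takes values in a line, and is a bundle of circles away from $0$. The classes of weight one form the complex $\mathcal P^1$, which is supported at the origin. So the odd steps of the perverse filtration, absent for holomorphic maps, are needed here.
\end{example}

\section{Appendix}
\stepcounter{subsection}

We prove Proposition \ref{geom}. Fix a point of $\M$ with $\|h\|\le Ct$, with its harmonic metric. Sections and forms take values in ${\rm End}\,E$ and are $\Gamma$-invariant; their norms $\|\cdot\|$ are $L^2$-norms. The tangent space of $\M$ consists of the $1$-forms $a$ with $\nabla a=0$ and $\nabla^*a=0$.

By (\ref{simp}), $|\Phi|\lesssim t$. The derivative of $\tr\phi^i$ along $a$ is therefore $O(t^{i-1}\|a\|)$, which gives the bound on $dh_t$.

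The curvature of $\nabla^u$ is $-\Phi\wedge\Phi$. If we multiply lengths on $X$ by $t$, then $\nabla$ has bounded coefficients in a radial unitary gauge on each unit disc. Interior estimates for the elliptic operator $\nabla+\nabla^*$ give, in the original metric,
\begin{equation}\label{sup}
\sup|a|\lesssim t\|a\|+t^{-1}\sup|\nabla^*a|\qquad\text{for $1$-forms with }\nabla a=0.
\end{equation}
On sections, harmonicity gives $\nabla^*\nabla=(\nabla^u)^*\nabla^u+(\ad\Phi)^*\ad\Phi$. This operator preserves Hermitian sections.

\begin{lemma}\label{gap}
If $f$ is a section which is $L^2$-orthogonal to the identity, then $\|f\|^2\lesssim\Lambda\|\nabla f\|^2$.
\end{lemma}

\begin{proof}
Let $f$ be a Hermitian eigensection of norm one, orthogonal to the identity, with eigenvalue $\lambda\le1$. Kato's inequality gives $\sup|f|\lesssim1$, and then (\ref{sup}) gives $\sup|\nabla f|^2\lesssim\lambda t^2$. For $1\le k\le n$, the eigenvalue equation implies
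\[
|\Delta\tr f^k|\lesssim\lambda+|\nabla^uf|^2+|[\Phi,f]|^2=\lambda+|\nabla f|^2.
\]
The right side is $O(\lambda)$ in $L^1$ and $O(\lambda t^2)$ in $L^\infty$. Since the Green function of $X$ has a logarithmic singularity, the oscillation of $\tr f^k$ is $O(\lambda\Lambda)$.

Suppose that $\lambda\Lambda$ is small. The eigenvalues of $f$ are then nearly constant on $X$. As $\|f\|=1$ and $\int\tr f=0$, they fall into two nonempty groups, separated by a gap bounded below. Let $\pi$ be the spectral projection onto one group. It is smooth and $\Gamma$-invariant, and $|\nabla\pi|\lesssim|\nabla f|$. Up to a constant, the Chern--Weil form of its image is
\[
\tr(\pi\,\nabla^u\pi\wedge\nabla^u\pi)-\tr(\pi\Phi(1-\pi)\wedge\Phi\pi)=O(|\nabla\pi|^2).
\]
The degree of the image is thus an integer of size $O(\lambda)$, so it is zero. For an equivariant bundle of degree zero, the product over the cone points of its local eigenvalues is $1$. This contradicts genericity.
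\end{proof}

On a surface, the Sobolev inequality reads $\|v\|_{L^{2p}}^2\lesssim p\,\|v\|^2_{H^1}$. Apply it to $v=|f|$ with $p=\Lambda$. Together with H\"older's and Kato's inequalities, (\ref{sup}) and Lemma \ref{gap}, it shows that for every tangent vector $a$ and every $f$ orthogonal to the identity,
\begin{equation}\label{prod}
\int_X|a|^2|f|^2\lesssim t^{2/p}\|a\|^2\cdot p\,\Lambda\|\nabla f\|^2\lesssim\Lambda^2\|a\|^2\|\nabla f\|^2.
\end{equation}

\smallskip\noindent\emph{Curvature.} The manifold $\M$ is the quotient, by the unitary gauge group, of the zero set $\mathcal S$ of a hyperk\"ahler moment map on the flat space of connections \cite[\S6]{Hi}. Its curvature is given by the formulas of Gauss and O'Neill; compare \cite{BiS}.

The vertical space consists of the forms $\nabla f$ with $f$ skew-Hermitian. The normal space of $\mathcal S$ is the orthogonal sum of the images of the vertical space under the three complex structures. Let $a,a'$ be horizontal unit vectors, and let $\mathsf q$ be the identity or one of these complex structures. The O'Neill tensor, or respectively the second fundamental form, evaluated on $(a,a')$, has inner product $\pm\langle a',\mathsf q[a,f]\rangle$ with $\mathsf q\nabla f$. By (\ref{prod}), both tensors are $O(\Lambda)$ on horizontal unit vectors. The sectional curvatures are therefore $O(\Lambda^2)$.

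\smallskip\noindent\emph{Injectivity radius.} Closed unit balls are compact, by the bound on $dh_t$ and the properness of $h$. In view of the curvature bound and Klingenberg's lemma, it remains to bound from below the length $l\le1$ of a geodesic loop at our point.

The horizontal lift of the loop is a unit speed geodesic of $\mathcal S$, with acceleration $O(\Lambda)$ in the space of connections. It starts at $\nabla$ with some velocity $a$, and ends at $\nabla+G^{-1}\nabla G$ for a unitary gauge transformation $G$. Hence
\[
\|\nabla G\|\le l,\qquad\langle\nabla G,Ga\rangle=\langle G^{-1}\nabla G,a\rangle=l+O(\Lambda l^2).
\]
Write $G=c+f$, with $c$ a constant scalar and $f$ orthogonal to the identity. Since $\nabla^*a=0$, we have $\langle\nabla G,Ga\rangle=\langle\nabla f,fa\rangle$, which is $O(\Lambda l^2)$ by (\ref{prod}). Therefore $l\gtrsim\Lambda^{-1}$. \qed

\end{document}
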